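\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm}
\usepackage{algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{defn}{Definition}
\newtheorem*{rrule}{R-Rule}

\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Ex}{\mathbb{E}}

\title{Single-Exponential Sparsification for SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every $k$-CNF formula on $n$ variables is a disjunction of at most
$2^{\eps n}$ $k$-CNF formulas with at most $(C\eps^{-1}\log(2/\eps))^{k-1}n$ clauses each,
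where $C$ is an absolute constant. The formulas can be found in $O^*(2^{\eps n})$ time.
This improves the bound $(k/\eps)^{O(k)}n$ obtained by Calabro, Impagliazzo and Paturi
in 2006, and the single-exponential dependence on $k$ is optimal.
It follows that if SAT with $n^{1+\gamma}$ clauses can be solved in $(2-\Omega(1))^n$ time
for some $\gamma>0$, then so can SAT with $n^c$ clauses for each fixed $c$.
The proof replaces branching on sunflowers by a random greedy process.
\end{abstract}

\section{Introduction}

SAT asks whether a formula in conjunctive normal form (CNF) has a satisfying assignment.
Exact algorithms for it are usually measured by the number $n$ of variables or by the
number $m$ of clauses. The sparsification lemma of Impagliazzo, Paturi and Zane~\cite{IPZ}
connects the two measures. It writes a formula with at most $k$ literals per clause as a
disjunction of $2^{\eps n}$ formulas with at most $\Delta(k,\eps)\,n$ clauses each, so that
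any bound in $m$ gives a bound in $n$. The density $\Delta(k,\eps)$ is the price of this
conversion. In this paper we determine how it grows with $k$.

\subsection{Related Works}

In terms of $m$, branching algorithms reached $O^*(1.239^m)$~\cite{Hirsch}, then
$O^*(1.234^m)$~\cite{Yamamoto}, and then $O^*(1.2226^m)$ in the work of Chu, Xiao and
Zhang~\cite{CXZ}.\footnote{$O^*$ hides factors polynomial in the input length. Logarithms
are to base 2.} In October 2026, two preprints~\cite{Anthropic,OpenAI} gave subexponential
algorithms for every fixed width $k$. We do not use these algorithms, but they make growing
width the case of interest. Whether general SAT has a \emph{fixed saving}, that is, an
$O^*(2^{(1-\sigma)n})$-time algorithm for a constant $\sigma>0$, is still
open (see~\cite{CMZ}).

The original bound on $\Delta(k,\eps)$ was doubly exponential in $k$~\cite{IPZ}.
Calabro, Impagliazzo and Paturi~\cite{CIP} lowered it to $(k/\eps)^{O(k)}$.
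Miltersen, Radhakrishnan and Wegener~\cite{MRW} showed that exponential growth in $k$ is
unavoidable for small $\eps$. The gap between $2^{\Theta(k)}$ and $k^{\Theta(k)}$ matters at
width $k=\Theta(\log n)$, which is the width to which formulas of polynomial size
reduce~\cite{Schuler}. At this width the density is polynomial only if the base of the
exponential does not grow with $k$.

Sparsification is closely related to hypergraph containers, as explained by Koana, Kumabe
and Nederlof~\cite{KKN}. The corresponding loss in the container lemma was reduced to a
factor quadratic in $k$ by Campos and Samotij~\cite{CS}, and recently to a logarithmic
factor~\cite{CPP}. Single-exponential bounds are known for two different tasks:
approximating a formula under the uniform distribution~\cite{LWZ}, and preserving one
optimal solution of Set Cover~\cite{CMZ,KKN}.

We prove the sparsification lemma with a base independent of $k$ (Theorem~\ref{thm:main}).
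A lower bound matches this base up to a factor $O(\log(1/\eps))$.
Table~\ref{tab:history} compares the bounds.

\begin{table}[h!]
\caption{Clauses per variable after sparsifying into $2^{\eps n}$ formulas}
\label{tab:history}
\centering
\begin{tabular}{ll}
\hline
density & reference\\
\hline
doubly exponential in $k$ & \cite{IPZ}\\
$(k/\eps)^{O(k)}$ & \cite{CIP}\\
$(C\eps^{-1}\log(2/\eps))^{k-1}$ & \textbf{Theorem~\ref{thm:main}}\\
\hline
at least $(1/(8\eps))^{k-1}/100$, if clauses are only shortened
 & \textbf{Proposition~\ref{prop:lower}}\\
\hline
\end{tabular}
\end{table}

The new bound also applies to formulas of unbounded width. For all constants $c$ and
$\gamma>0$, every formula with $n^c$ clauses is a disjunction of $2^{(1-\Omega(1))n}$
formulas with $n^{1+\gamma}$ clauses (Theorem~\ref{thm:poly}). Santhanam and
Srinivasan~\cite{SS} proved that this is false with $O(n)$ in place of $n^{1+\gamma}$.
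We deduce that a fixed saving for $n^{1+\gamma}$ clauses implies a fixed saving for each
polynomial number of clauses (Corollary~\ref{cor:saving}). We also extend the duality
between width and density from~\cite{CIP}, and the depth-three lower bound
from~\cite{IPZ}, to logarithmic width.

\subsection{The Techniques}

The proofs in~\cite{IPZ,CIP} branch on the common part of many clauses. They need a separate
threshold for each clause size, and they lose a factor polynomial in $k$ between
consecutive sizes.

We branch on a whole set $W$ of literals, of size up to a small constant times $n$, and ask
whether all of them are false. As in the container method~\cite{KW}, $W$ serves as a
fingerprint of an assignment. We choose $W$ so that the answer `yes' makes the formula
sparse at once. The answer `no' is only recorded. No set is tried twice, so the number of
branches is at most the number of small sets.

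The recorded answers form an exponentially long list with no useful structure. So we need
to find a suitable $W$ in an \emph{arbitrary} downward closed family. We grow it by the
random greedy process. For independent sets in graphs, this process is known to leave a
sparse remainder~\cite{BFS}. We prove such a statement for all $k$ by splitting each clause
into two halves. One half is handled by induction. The other is handled by the
minimal-fragment argument of Park and Pham~\cite{PP}, which builds on~\cite{ALWZ}.
The usual iteration of that argument loses a factor $\log k$ in the base. Our recursion
avoids this loss by giving geometrically less time to narrower clauses, which can afford a
larger base.

\section{Preliminaries}

A \emph{clause} is a set of literals on distinct variables, and a \emph{formula} is a set of
clauses. An assignment satisfies a formula exactly when its set of false literals contains
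no clause. A \emph{$k$-CNF}, or formula of \emph{width} at most $k$, has at most $k$
literals in each clause.

A formula $\cG$ is a \emph{shortening} of $\cF$ if each clause of $\cF$ contains a clause of
$\cG$ and each clause of $\cG$ is contained in a clause of $\cF$. A shortening of $\cF$
implies $\cF$. The formulas produced in~\cite{IPZ,CIP} are shortenings, and so are ours.

For $0<x\le 1/2$, a set of size $N$ has at most $2^{Nx\log(e/x)}$ subsets of size at most
$xN$.

A \emph{complex} on a finite set $V$ of \emph{vertices} is a nonempty family $\cK$ of subsets
of $V$ that is closed under taking subsets. Its members are \emph{faces}, and the other
subsets of $V$ are \emph{non-faces}. A set $T$ is \emph{blocked} by a face $W$ if
$W\cup T\notin\cK$. The sets not blocked by $W$ form a complex on $V$, the \emph{link}
$\cK/W$.

\begin{defn}[Covers]
Let $W$ be a face and let $\cH$ be a family of sets blocked by $W$. A \emph{$W$-cover} of
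$\cH$ is a family $\cG$ of sets blocked by $W$ such that every member of $\cH$ contains a
member of $\cG$. The minimum size of a $W$-cover is denoted by $\tau(\cH,W)$.
\end{defn}

We use three immediate facts. A $W$-cover is a $W'$-cover for every face $W'\supseteq W$.
If every member of $\cH$ contains a member of $\cH'$, then a cover of $\cH'$ is a cover of
$\cH$. Every member of a minimum cover of $\cH$ is contained in a member of $\cH$.

\section{The Reduction Rule}

In this section and the next, $\cF$ is a $k$-CNF on $n$ variables, $V$ is the set of its
$N=2n$ literals, and $\cK$ is a complex on $V$ in which all clauses of $\cF$ are non-faces.
Our only reduction rule depends on a face $W$.

\begin{rrule}
Scan the clauses of $\cF$ in a fixed order, and let $E$ be the current clause. If $E\cap E'$
is blocked by $W$ for some previously kept clause $E'$, replace $E$ by $E\cap E'$ for the
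first such $E'$. Otherwise \emph{keep} $E$. At the end, delete duplicate clauses.
\end{rrule}

Let $R_W(\cF)$ be the resulting formula, and let $P_W(\cF)$ be the set of kept clauses.

\begin{lemma}\label{lem:rule}
The formula $R_W(\cF)$ is a shortening and a $W$-cover of $\cF$, and it has at most
$2^k|P_W(\cF)|$ clauses. Every $\cP\subseteq P_W(\cF)$ satisfies $\tau(\cP,W)=|\cP|$.
\end{lemma}

\begin{proof}
Each clause is kept or is replaced by a blocked subset of itself. A kept clause is blocked
because it is a non-face. Every resulting clause is a subset of a kept clause, which gives
the size bound. The intersection of two kept clauses is not blocked, so no blocked set lies
in two of them. This gives the last statement.
\end{proof}

\section{The Branching Paradigm}

\subsection{Good faces}

We branch on small faces for which the rule leaves few clauses. Fix a parameter
$0<p\le 1/2$.

\begin{defn}[Good faces]
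A face $W$ is \emph{good} if $|W|\le 3pN$ and $|R_W(\cF)|\le 6\cdot 2^{53k}p^{1-k}N$.
\end{defn}

\begin{lemma}\label{lem:good}
Every complex in which all clauses of $\cF$ are non-faces has a good face.
\end{lemma}

Lemma~\ref{lem:good} is proved in Sections~\ref{sec:prop} and~\ref{sec:detail}.
We first derive the main theorem from it. Constants have not been optimized.

\subsection{The algorithm and its analysis}

We may assume that $\cF$ has no empty clause, since otherwise it is the empty disjunction.
Algorithm~\ref{alg} stores the faces already tried in a list $\cL$.

\begin{algorithm}[h!]
\caption{Sparsify$(\cF,p)$}
\label{alg}
\begin{algorithmic}[1]
\STATE Let $\cL$ be the empty list.
\REPEAT
\STATE Let $\cK$ consist of the sets of literals that contain no clause of $\cF$ and no
member of $\cL$.
\STATE Among the faces $W$ of $\cK$ with $|W|\le 3pN$, choose one that minimizes
$|R_W(\cF)|$.
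\STATE Output $R_W(\cF)$ and append $W$ to $\cL$.
\UNTIL{$W=\emptyset$}
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
Let $k\ge2$ and $0<\eps\le1$, and put $\Lambda_\eps=2^{119}\eps^{-1}\log(2/\eps)$.
Every $k$-CNF $\cF$ on $n$ variables is equivalent to the disjunction of at most
$2^{\eps n}$ shortenings of $\cF$, each with at most $\Lambda_\eps^{k-1}n$ clauses.
They can be computed deterministically in $O^*(2^{\eps n})$ time, where the hidden
polynomial does not depend on $k$.
\end{theorem}

\begin{proof}
Let $L=\lceil\log(2/\eps)\rceil$ and run Algorithm~\ref{alg} with $p=\eps/(192L)$.
We have $\log(e/(3p))\le\log(32e)+L+\log L\le 9L$, and so $3p\log(e/(3p))\le\eps/6$.
Hence the number $Q$ of sets of at most $3pN$ literals is at most $2^{\eps n/3}$.

First, we bound the running time. Until $\emptyset$ is appended to $\cL$, the family $\cK$
contains $\emptyset$, so it is a complex and line 4 has a candidate. A chosen set is never
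a face again. Thus there are at most $Q$ iterations, and the last one chooses $\emptyset$.
An iteration applies the rule to at most $Q$ sets. Each application makes polynomially many
membership tests in $\cK$, and each test scans $\cF$ and $\cL$. The total time is
$O^*(Q^3)=O^*(2^{\eps n})$.

Second, Lemma~\ref{lem:good} shows that each output has at most
$12\cdot2^{53k}p^{1-k}n$ clauses. This is at most $\Lambda_\eps^{k-1}n$, because
$12\cdot2^{53k}\le2^{110(k-1)}$ and $1/p\le2^9\eps^{-1}\log(2/\eps)$.

Last, we prove equivalence. Each output is a shortening, so it implies $\cF$.
Conversely, let $I$ be the set of false literals of an assignment that satisfies $\cF$.
Consider the first iteration in which $W\subseteq I$. It exists because the last $W$ is
empty. In this iteration $I$ contains no clause of $\cF$ and no earlier member of $\cL$, so
$I$ is a face. Hence no subset of $I$ is blocked by $W$. All clauses of $R_W(\cF)$ are
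blocked by $W$, so the assignment satisfies $R_W(\cF)$.
\end{proof}

\section{Some Properties of the Random Greedy Process}\label{sec:prop}

Let $\cK$ be any complex on a set $V$ of $N\ge1$ vertices. Give the vertices independent
arrival times, exponentially distributed with mean 1. Start from the empty face. When a
vertex arrives, add it if the result is a face, and reject it otherwise.
Let $W_t$ be the face at time $t$.

The process can be \emph{restarted} at any time $s$. Given the history up to $s$, the future
$(W_{s+t})_{t\ge0}$ is distributed as $(W_s\cup W'_t)_{t\ge0}$, where $W'$ is the process of
the link $\cK/W_s$. Indeed, the remaining waiting times are again independent exponentials.
Letting the other vertices arrive a second time has no effect, since each of them belongs to
$W_s$ or is blocked by $W_s$.

The first lemma says that a set which could be added at the end could also have arrived
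early, without changing any other decision.

\begin{lemma}\label{lem:plant}
Let $0<\delta\le1$, $t\ge\delta$ and $B\subseteq V$. For every set $\cA$ of pairs of faces,
\[
\Pr[(W_\delta\cup B,\,W_t\cup B)\in\cA]\le(2/\delta)^{|B|}\Pr[(W_\delta,W_t)\in\cA].
\]
\end{lemma}

\begin{proof}
For each vertex of $B$ that arrives after time $\delta$, replace its arrival time by an
independent exponential conditioned to be at most $\delta$. Let $\widetilde W$ be the process
with these new times. Its law is that of the original process conditioned on all of $B$
arriving by time $\delta$. This event has probability
$(1-e^{-\delta})^{|B|}\ge(\delta/2)^{|B|}$. So it suffices to show that, whenever
$W_t\cup B$ is a face, $\widetilde W_s=W_s\cup B$ for $\delta\le s\le t$.

Assume that $W_t\cup B$ is a face. We check that
$W_s\subseteq\widetilde W_s\subseteq W_s\cup B$ is preserved at every arrival up to time $t$.
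A vertex of $B$ is accepted by the new process, because the resulting set lies in
$W_t\cup B$. It arrives there no later than in the original process.
A vertex outside $B$ arrives at the same time in both. If the original process accepts it,
so does the new one, again because the resulting set lies in $W_t\cup B$.
If the original process rejects it, so does the new one, whose current face contains the
original face. Finally, $B\subseteq\widetilde W_s$ for $s\ge\delta$.
\end{proof}

Lemma~\ref{lem:plant} lets us apply the argument of Park and Pham~\cite{PP}, although
$W_\delta$ does not have a product distribution.

\begin{lemma}\label{lem:frag}
Let $0<\delta\le1$, $\ell\ge1$ and $T\subseteq V$. Consider the random family
\[
\cH_T=\{T\cup B:\ |B|\le\ell,\ T\cup B\notin\cK,\ W_\delta\cup B\in\cK\}.
\]
Then $\Ex\,\tau(\cH_T,W_\delta)\le(4/\delta)^\ell$.
\end{lemma}

\begin{proof}
Let $\cB=\{B:|B|\le\ell,\ T\cup B\notin\cK\}$. This family is not random.
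Call $X$ a \emph{fragment} if $X$ is inclusion-minimal among the sets
$B\setminus W_\delta$ with $B\in\cB$, and $W_\delta\cup X$ is a face.
For every fragment $X$, the set $T\cup X$ is blocked by $W_\delta$.
Every $B\in\cB$ with $W_\delta\cup B\in\cK$ contains a fragment. So the sets $T\cup X$ form
a $W_\delta$-cover of $\cH_T$, and it remains to count fragments.

For each face $Z$ that contains a member of $\cB$, fix one such member $b(Z)$.
Let $\cA_X$ be the set of faces $Z$ for which $b(Z)$ is defined and contains $X$.
Each face lies in $\cA_X$ for at most $2^\ell$ sets $X$.

Suppose that $X$ is a fragment, and put $Z=W_\delta\cup X$. Then $Z$ contains a member of
$\cB$, and $b(Z)\setminus W_\delta\subseteq X$. By minimality, equality holds, so
$Z\in\cA_X$. By Lemma~\ref{lem:plant} with $t=\delta$, the expected number of fragments is
at most
\[
\sum_{|X|\le\ell}\Pr[W_\delta\cup X\in\cA_X]
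\le(2/\delta)^\ell\sum_X\Pr[W_\delta\in\cA_X]\le(4/\delta)^\ell. \qedhere
\]
\end{proof}

\section{Detailed Analysis}\label{sec:detail}

We now prove Lemma~\ref{lem:good}. For a fixed vertex set $V$ of size $N\ge1$, define
\[
g_k(t)=\frac1N\max_{\cK,\cH}\ \Ex\,\tau(\cH,W_t),
\]
where $\cK$ ranges over complexes on $V$ and $\cH$ over families of non-faces of size at most
$k$. We have $1\le g_k(t)\le2^N$ and $g_1(t)=1$, and $g_k(t)$ is nondecreasing in $k$.

Suppose that $\cH$ is determined by the history up to time $s$ and consists of sets of size
at most $k$ blocked by $W_s$. Restarting at time $s$ gives
\begin{equation}\label{eq:restart}
\Ex\,\tau(\cH,W_{s+t})\le Ng_k(t).
\end{equation}

\subsection{Splitting the clauses}

\begin{lemma}\label{lem:half}
Let $0<\delta\le1$, $\lambda=(4/\delta)^\ell$ and $G=Ng_\ell(\delta)$.
If $\cH$ consists of $M$ non-faces of size at most $2\ell$, then
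\[
\Ex\,\tau(\cH,W_{4\delta})\le G+2\lambda\sqrt{MG}.
\]
\end{lemma}

\begin{proof}
Assume $M\ge1$. Write each $E\in\cH$ as $B_E\cup U_E$ with $|B_E|,|U_E|\le\ell$.
For any two faces $A\subseteq A'$, fix a minimum $A'$-cover $\cG(A,A')$ of the family of
\emph{all} sets of size at most $\ell$ that are blocked by $A$. Put
\[
\pi(T)=\Pr[T\in\cG(W_\delta,W_{2\delta})].
\]
By~\eqref{eq:restart}, $\sum_T\pi(T)\le G$. Let $\theta=\sqrt{G/M}$. Call $T$ \emph{heavy}
if $\pi(T)\ge\theta$, and \emph{light} otherwise. There are at most $G/\theta$ heavy sets,
and they do not depend on the outcome of the process.

Suppose that $B_E$ is not blocked by $W_{3\delta}$. Then $W_\delta\cup B_E$ and
$W_{2\delta}\cup B_E$ are faces. The first of them blocks $U_E$, since $E$ is a non-face.
So we can choose
\begin{equation}\label{eq:TE}
T_E\subseteq U_E\quad\text{with}\quad T_E\in\cG(W_\delta\cup B_E,\,W_{2\delta}\cup B_E).
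\end{equation}
By the definition of a cover, $T_E\cup B_E$ is blocked by $W_{2\delta}$.
We cover the members of $\cH$ in three cases.

\textbf{Case 1.} $B_E$ is blocked by $W_{3\delta}$:
The family of these sets $B_E$ is determined at time $3\delta$. By~\eqref{eq:restart}, it
has a $W_{4\delta}$-cover of expected size at most $G$. This also covers the corresponding
sets $E$.

\textbf{Case 2.} $B_E$ is not blocked by $W_{3\delta}$, and $T_E$ is light:
We cover $E$ by itself. Fix $E$ and a light $T\subseteq U_E$. By~\eqref{eq:TE} and
Lemma~\ref{lem:plant}, applied with $B=B_E$, $t=2\delta$ and
$\cA=\{(A,A'):T\in\cG(A,A')\}$, the probability that $T_E$ is defined and equals $T$ is at
most $(2/\delta)^\ell\theta$. There are at most $2^\ell$ choices of $T$. So the expected
number of sets $E$ in this case is at most $M\lambda\theta$.

\textbf{Case 3.} $B_E$ is not blocked by $W_{3\delta}$, and $T_E$ is heavy:
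Fix a heavy $T$. Restart at time $2\delta$ and apply Lemma~\ref{lem:frag} to the link
$\cK/W_{2\delta}$. If $T_E=T$, then $T\cup B_E$ is blocked by $W_{2\delta}$, while $B_E$ is
not blocked by $W_{3\delta}$. So the subset $T\cup B_E$ of $E$ lies in the family $\cH_T$ of
that lemma. All sets $E$ with $T_E=T$ therefore have a common $W_{3\delta}$-cover of
expected size at most $\lambda$. Summing over the heavy sets gives at most
$\lambda G/\theta$.

The union of the three covers is a $W_{4\delta}$-cover of $\cH$. Its expected size is at
most $G+M\lambda\theta+\lambda G/\theta=G+2\lambda\sqrt{MG}$.
\end{proof}

\subsection{Solving the recurrence}

\begin{lemma}\label{lem:const}
For all $k\ge1$ and $N\ge1$, we have $g_k(\ln2)\le2^{52k}$.
\end{lemma}

\begin{proof}
Let $\cH$ consist of non-faces of size at most $2\ell$, and let $0<t\le1$.
At time $t/2$, take a minimum $W_{t/2}$-cover of $\cH$. Its members have size at most
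$2\ell$, and its expected size is at most $Ng_{2\ell}(t/2)$.
Restart, and apply Lemma~\ref{lem:half} with $\delta=t/8$ to this cover in the link
$\cK/W_{t/2}$. Since the square root is concave, we obtain
\begin{equation}\label{eq:rec}
g_{2\ell}(t)\le g_\ell(t/8)+2(32/t)^\ell\sqrt{g_{2\ell}(t/2)\,g_\ell(t/8)}.
\end{equation}

Let $a=2^{12}$. We claim that $g_\ell(t)\le(a/t)^{2\ell}$ for all $0<t\le1$ whenever $\ell$
is a power of two. This holds for $\ell=1$. Assume it for $\ell$, and let
\[
S=\sup_{0<t\le1}g_{2\ell}(t)\,(t/a)^{4\ell}.
\]
The supremum is finite because $g_{2\ell}\le2^N$. Substituting into~\eqref{eq:rec} gives
\begin{align*}
g_{2\ell}(t)\,(t/a)^{4\ell}
&\le\Bigl[(8a/t)^{2\ell}+2(32/t)^\ell\sqrt S\,(2a/t)^{2\ell}(8a/t)^\ell\Bigr](t/a)^{4\ell}\\
&=(8t/a)^{2\ell}+2(2^{10}/a)^\ell\sqrt S\\
&\le\tfrac12+\tfrac12\sqrt S.
\end{align*}
Hence $S\le(1+\sqrt S)/2$, so $S\le1$. This proves the claim for $2\ell$.

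Now take a power of two $\ell$ with $k\le\ell<2k$. Since $a/\ln2<2^{13}$, we get
$g_k(\ln2)\le2^{26\ell}\le2^{52k}$.
\end{proof}

\subsection{Finding a good face}

It remains to make the face small. We obtain the exponent $k-1$ by applying
Lemma~\ref{lem:const} to a random sample of the literals.

\begin{proof}[Proof of Lemma~\ref{lem:good}]
Put each literal into a set $Y$ independently with probability $2p$. Run the greedy process
on the complex $\{Z\in\cK:Z\subseteq Y\}$, with vertex set $Y$, until time $\ln2$.
Let $W$ be the resulting face. Each literal of $Y$ arrives in time with probability $1/2$,
so $\Ex|W|\le pN$.

Let $\cF[Y]$ be the set of clauses contained in $Y$. A cover in the restricted complex is
also a cover in $\cK$. So Lemma~\ref{lem:const} gives
\[
\Ex\,\tau(\cF[Y],W)\le2^{52k}\,\Ex|Y|=2^{52k}\cdot2pN.
\]

Condition on the literals of $Y$ that arrive in time and on their arrival times. This fixes
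$W$, and hence $P_W(\cF)$. Each other literal lies in $Y$ independently with probability
$p/(1-p)\ge p$. Thus each clause of $P_W(\cF)$ lies in $\cF[Y]$ with probability at least
$p^k$. By Lemma~\ref{lem:rule}, $|P_W(\cF)\cap\cF[Y]|\le\tau(\cF[Y],W)$. Therefore
\[
\Ex|P_W(\cF)|\le p^{-k}\,\Ex\,\tau(\cF[Y],W)\le2\cdot2^{52k}p^{1-k}N.
\]
By Markov's inequality, with probability at least $1/3$ we have both $|W|\le3pN$ and
$|P_W(\cF)|\le6\cdot2^{52k}p^{1-k}N$. By Lemma~\ref{lem:rule}, such a face is good.
\end{proof}

\section{Tightness and Consequences}

\subsection{A lower bound}

\begin{prop}\label{prop:lower}
Let $k\ge2$ and $0<\eps\le2^{-12}$. For every sufficiently large $n$ there is a $k$-CNF
$\cF$ on $n$ variables with the following property. If $\cF$ is the disjunction of at most
$2^{\eps n}$ shortenings, then one of them has at least $(8\eps)^{1-k}n/100$ clauses.
\end{prop}

\begin{proof}
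Let $q=4\eps$ and $M=\lfloor q^{1-k}n/8\rfloor$. Draw $M$ independent clauses, each a uniform
set of $k$ positive literals. Put
\[
\mu=2^{-k}M=(1-o(1))(8\eps)^{1-k}n/16\ge(32-o(1))n.
\]
A fixed set of at least $n/2$ variables contains at least $(1-o(1))\mu$ of the draws in
expectation. By the Chernoff bound, it contains fewer than $\mu/3$ with probability at most
$e^{-3n}$. The expected number of pairs of draws that share two variables is
$O_{k,\eps}(1)$. So we can fix $\cF$ such that every set of at least $n/2$ variables
contains at least $\mu/3$ draws, and at most $\sqrt n$ pairs of draws share two variables.

Set each variable to 0 independently with probability $q$, and to 1 otherwise. By Harris's
inequality, $\cF$ is satisfied with probability at least
$(1-q^k)^M\ge e^{-2q^kM}\ge e^{-\eps n}$. A shortening with more than $n/2$ unit clauses is
satisfied with probability at most $e^{-qn/2}=e^{-2\eps n}$.
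Since $2^{\eps n}e^{-2\eps n}<e^{-\eps n}$, the disjunction includes a satisfiable
shortening $\cG$ with at most $n/2$ unit clauses.

At least $\mu/3$ draws avoid the variables of these unit clauses. Each of them contains a
clause of $\cG$ with at least two literals. After at most $\sqrt n$ draws are discarded,
these clauses of $\cG$ are distinct. Hence $|\cG|\ge\mu/3-\sqrt n$, which proves the bound.
\end{proof}

Allowing arbitrary formulas in place of shortenings cannot remove the exponential growth
either. Let $1/\eps$ be an integer and $n=k/\eps$. The positive $k$-CNFs define at least
$2^{\binom nk}$ functions. Disjunctions of $2^{\eps n}=2^k$ formulas with at most $s$ clauses
define at most $4^{ns2^k}$ functions. Since $\binom nk\ge\eps^{-k}$, some $k$-CNF needs
$s/n\ge\eps^{2-k}/(k^22^{k+1})$.

\subsection{Formulas of polynomial size}

We combine Theorem~\ref{thm:main} with Schuler's width reduction, whose proof we recall.

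\begin{lemma}[\cite{Schuler}]\label{lem:schuler}
Let $w\ge1$. A formula with $m$ clauses is a disjunction of \emph{leaves}. Each leaf fixes
$jw$ variables, for some $j\ge0$, and imposes a $w$-CNF with at most $m$ clauses on the
others. For each $j$ there are at most $\binom{m+j}{j}\le(m+1)^j$ leaves. They can be listed
in polynomial time per leaf.
\end{lemma}

\begin{proof}
While some clause has more than $w$ literals, choose $w$ of them and branch. Either shorten
the clause to these literals, or set all of them to 0 and simplify. A path to a leaf takes
the first branch at most $m$ times. Pad the path with such steps until there are exactly
$m$. Distinct leaves give distinct padded paths, and the bound follows.
\end{proof}

\begin{theorem}\label{thm:poly}
For all constants $c\ge1$ and $\gamma,\eps\in(0,1]$ there is $\alpha>0$ such that the
following holds for large $n$ and $n'=\lfloor\alpha n\rfloor$. Every formula with $n$
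variables and at most $n^c$ clauses is the disjunction of at most
$4\cdot2^{n-(1-\eps)n'}$ formulas, each of which fixes $n-n'$ variables and has at most
$(n')^{1+\gamma}$ clauses on the other $n'$. They can be computed deterministically in
$O^*(2^{n-(1-\eps)n'})$ time.
\end{theorem}

\begin{proof}
Let the formula have $m\ge1$ clauses, and put
\[
w=2\lceil\log(m+1)\rceil,\qquad
k=\Bigl\lfloor\frac{\gamma\log n}{2\log\Lambda_\eps}\Bigr\rfloor.
\]
Since $m2^w\le n^{O(c)}$ and $k=\Omega(\log n)$, there is a constant $0<\alpha\le1/4$ with
$m2^w(2\alpha)^k<1$ for large $n$.

Apply Lemma~\ref{lem:schuler}. At most $2^{jw/2}$ leaves fix $jw$ variables, so together
they have at most $2^{n-jw/2}$ assignments to their free variables. All leaves together have
at most $2^{n+1}$ such assignments. The leaves with $jw>n/2$ have at most
$2^{3n/4+1}\le2^{n-n'+1}$. For these leaves we output each satisfying assignment separately,
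using $n'$ unit clauses.

Every other leaf has at least $n/2$ free variables. Choose a uniform set $Y$ of $n'$ of them.
Count the pairs consisting of a clause and $k$ of its variables that all lie in $Y$.
Their expected number is at most $m2^w(2\alpha)^k<1$. The method of conditional expectations
finds, in polynomial time, a set $Y$ with no such pair.

Each assignment to the free variables outside $Y$ leaves a $k$-CNF on $Y$. Over all leaves
there are at most $2^{n-n'+1}$ of these. Apply Theorem~\ref{thm:main} to each. It returns at
most $2^{\eps n'}$ formulas with at most
$\Lambda_\eps^kn'\le n^{\gamma/2}n'\le(n')^{1+\gamma}$ clauses.
Adding the two contributions gives the bounds on the number of formulas and on the time.
\end{proof}

\begin{cor}\label{cor:saving}
Suppose that, for some $\gamma,\sigma\in(0,1)$, SAT with at most $n^{1+\gamma}$ clauses can
be solved in $O^*(2^{(1-\sigma)n})$ time. Then for every $c$ there is $\sigma_c>0$ such that
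SAT with at most $n^c$ clauses can be solved in $O^*(2^{(1-\sigma_c)n})$ time.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:poly} with $\eps=\sigma/2$ and solve each resulting formula on its
$n'$ variables. The total time is $O^*(2^{n-\sigma n'/2})$.
\end{proof}

This argument needs a base independent of $k$. A growing base would force $k=o(\log n)$ in
the proof of Theorem~\ref{thm:poly}, and then $\alpha$ would tend to zero.

\subsection{Logarithmic width}

Let $s(\beta)$ be the infimum of the numbers $x\ge0$ such that SAT of width at most
$\beta\log n$ can be solved in $O^*(2^{xn})$ time. Define $d(\gamma)$ in the same way for
formulas of any width with at most $n^{1+\gamma}$ clauses. Both functions are nondecreasing.
The analogue of the next statement for constant width and constant density is
in~\cite{CIP}.

\begin{cor}
$\lim_{\beta\to0^+}s(\beta)=\lim_{\gamma\to0^+}d(\gamma)$.
\end{cor}

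\begin{proof}
Theorem~\ref{thm:main} gives $s(\beta)\le d(\gamma)+\eps$ whenever
$\beta\log\Lambda_\eps\le\gamma$. So the left side is at most the right side.
Conversely, apply Lemma~\ref{lem:schuler} with $w=\lfloor\beta\log n\rfloor$ to a formula
with $m\le n^{1+\gamma}$ clauses. For $J=\lfloor n/w\rfloor$, there are at most
$(J+1)\binom{m+J}{J}\le2^{(\gamma/\beta+o(1))n}$ leaves. Regarding each as a $w$-CNF on $n$
variables gives $d(\gamma)\le s(\beta)+\gamma/\beta$. Let $\gamma\to0$ and then
$\beta\to0$.
\end{proof}

Impagliazzo, Paturi and Zane~\cite{IPZ} used sparsification to prove a depth-three lower
bound for random quadratic polynomials at width $o(\log\log n)$. Their counting argument now
reaches logarithmic width.

\begin{cor}
For every $0<\eps<1$ there is $\beta>0$ with the following property. With probability
$1-o(1)$, a uniformly random polynomial $f$ of degree at most 2 in $n$ variables over
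$\mathbb F_2$ is not a disjunction of fewer than $2^{(1-\eps)n}$ formulas of width at most
$\beta\log n$.
\end{cor}

\begin{proof}
Take $\beta=1/(2\log\Lambda_{\eps/3})$. Call a formula \emph{small} if it has width at most
$\log n$ and at most $n^{3/2}$ clauses. There are $2^{O(n^{3/2}\log^2n)}$ small formulas.

Let $X\subseteq\{0,1\}^n$ have size at least $2^{\eps n/3}$. By the Sauer--Shelah lemma, $X$
takes all patterns on some $\Omega_\eps(n)$ coordinates. The products of two of these
coordinates are linearly independent on $X$. So $f$ equals 1 throughout $X$ with probability
$2^{-\Omega_\eps(n^2)}$. Hence, with probability $1-o(1)$, every small formula that implies
$f$ has fewer than $2^{\eps n/3}$ satisfying assignments, and $f$ is not identically zero.
A nonzero $f$ of degree at most 2 takes the value 1 at least $2^{n-2}$ times.

If $f$ is a disjunction of $r$ formulas of width at most $\beta\log n$, then by
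Theorem~\ref{thm:main} it is a disjunction of at most $r2^{\eps n/3}$ small formulas.
Thus $r2^{2\eps n/3}\ge2^{n-2}$, and $r\ge2^{(1-\eps)n}$ for large $n$.
\end{proof}

\section{Conclusion}

For every sufficiently small fixed $\eps$, the density needed in the sparsification lemma is
$2^{\Theta(k)}$. In particular, the lemma remains useful at logarithmic width.

We have not obtained a fixed saving for general SAT. Corollary~\ref{cor:saving} shows that,
for each fixed polynomial size, it would suffice to obtain one for $n^{1+\gamma}$ clauses.
Our decomposition also lacks two features of sunflower branching. Its formulas may share
satisfying assignments, so it does not directly preserve exact counts, and the list $\cL$
takes exponential space. It is open whether single-exponential density can be achieved with
disjoint formulas or in polynomial space. The factor $\log(1/\eps)$ between the bases of our
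upper and lower bounds also remains.

\end{document}
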